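\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\GG}{\mathbf G}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Hitchin surface subgroups of integral Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\GG$ be a simply connected simple Chevalley group of rank at least two. We prove that $\GG(\Z)$ contains the image of a Zariski dense Hitchin representation of a closed surface group. In particular this holds for $\SL_n(\Z)$ for all $n\ge3$ and for $\Sp_{2g}(\Z)$ for all $g\ge2$. Together with work of Audibert, this shows that every lattice in $\Sp_{2g}(\R)$, $g\ge 2$, contains a Zariski dense maximal surface subgroup.
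\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\head{Main result.} Let $\GG$ be a simply connected simple Chevalley group, such as $\SL_n$ or $\Sp_{2g}$, and let $\Sigma$ be a closed oriented surface of genus at least two. A representation $\pi_1\Sigma\to\GG(\R)$ is \emph{Hitchin} if its projection to the adjoint group can be deformed to a discrete faithful representation into a principal $\PSL_2(\R)$. Such representations are discrete and faithful \cite{FG}. This paper settles the question of whether there are integral ones.

\begin{theorem}\label{main}
If $\GG$ has rank at least two, then every finite index subgroup of $\GG(\Z)$ contains the image of a Zariski dense Hitchin representation of some closed surface group.
\end{theorem}

The rank assumption is necessary, since $\SL_2(\Z)$ is virtually free. We obtain no bound on the genus.

Hitchin representations into $\Sp_{2g}(\R)$ have maximal Toledo invariant \cite{BILW}. Audibert found Zariski dense maximal representations in all lattices of $\Sp_{2g}(\R)$, except those commensurable with $\Sp_{2g}(\Z)$ for odd $g$ \cite{Au2}. Theorem \ref{main} removes the exception.

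\begin{corollary}
For $g\ge2$, every lattice in $\Sp_{2g}(\R)$ contains the image of a Zariski dense maximal representation of a closed surface group.
\end{corollary}

\head{Related results.} For $\SL_3$, Theorem \ref{main} goes back to Kac and Vinberg \cite{KV}, and Long, Reid and Thistlethwaite gave infinite families \cite{LRT}. We quote this one case and prove all the others. Long and Thistlethwaite treated $\SL_4$ and $\SL_{2k+1}$ \cite{LT1,LT2}, and Audibert treated many further lattices in split groups \cite{Au1,Au3}. Audibert, Douba, Lee and Marquis used reflection groups to find Zariski dense surface subgroups of $\SL_n(\Z)$ for all $n\ge3$ \cite{ADLM}. To our knowledge, no Hitchin representation of a closed surface group into $\SL_n(\Z)$ was known for any even $n\ge6$.

In a different line of work, Kahn and Markovi\'c built surface subgroups of cocompact Kleinian groups by dynamical means \cite{KM1}. Kahn, Labourie and Mozes extended this to cocompact lattices in groups satisfying a flip assumption, which $\SL_n(\R)$ does not satisfy \cite{KLM}. Luo and Yu recently found non-Hitchin surface subgroups in all cocompact lattices of $\PSL_n(\R)$, $n\ge 4$ \cite{LY}. Kahn and Wright introduced \emph{umbrellas} to handle cusped hyperbolic 3-manifolds, and hoped that they would be useful in other non-compact settings \cite{KW}. Their idea is the basis of this paper.

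\head{Why even dimensions are different.} The usual arithmetic construction bends a cocompact Fuchsian group lying in a principal $\PSL_2(\R)$. For even $n$ there is none in $\SL_n(\Z)$. Its Zariski closure would be a $\Q$-form of $\SL_2$ with an even dimensional absolutely irreducible representation over $\Q$. Such a form is split, so its integer points are virtually free.

\head{Surfaces from hexagons.} We choose many long closed curves in $\GG(\Z)\backslash\GG(\R)$ at random, and try to fill in both sides of every curve with nearly Fuchsian right-angled hexagons. This asks for a non-negative solution of a finite linear system. Haar measure gives an approximate solution. In a compact part of the space the error can be absorbed, because hexagons are plentiful there. Far out in the cusp they are not.

\head{Umbrellas in higher rank.} Following Kahn and Wright, we carry the error from the cusp to a compact part along surfaces that are built by hand and tilt steadily downward. In rank one there is a single direction to avoid. Here there may be several short vectors at once, and they change as we move. Each determines a subvariety of codimension at least two in the flag variety. We tilt by pushing the limit curve of the surface off these subvarieties, at every place and every scale.

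\head{The comparison of exponents.} With our normalization of height, an umbrella descends at any chosen speed less than $1/3$. One that starts at height $h$ therefore has area at most about $e^{3h}$. The volume above height $h$ is $O(e^{-\beta h})$ for some $\beta>3$. As in \cite{KW}, the construction works because the second exponent is larger.

\head{Other borrowed ideas.} Approximate orbits and rational weights are used as in Bowen \cite{Bow}. Filling prescribed curves is in the spirit of Calegari and Walker \cite{CW}, and our absorption argument plays the role of the good pants homology \cite{KM2}. The height is a variant of that of Eskin, Margulis and Mozes \cite{EMM}. Perturbing one color class at a time comes from Donaldson \cite{Do}.

\head{Organization.} Section \ref{S:good} reduces the problem to linear equations. Section \ref{S:mix} collects facts about heights and Haar measure. Section \ref{S:umb} builds the umbrellas, and Section \ref{S:match} solves the equations. The appendix constructs limit curves and shows that the resulting representations are Hitchin.

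\section{Good planes and assemblies}\label{S:good}

\subsection{The groups}
From now on $\GG$ has rank at least two and is not $\SL_3$. Let $G$ be $\GG(\R)$ modulo its center. This is a connected group, with Lie algebra $\mathfrak g$. Fix a torsion-free finite index subgroup $\Gamma<\GG(\Z)$, view it in $G$, and give $X=\Gamma\backslash G$ volume one. We call elements of $G$ \emph{frames}. Fix a left-invariant Riemannian metric $d$ on $G$, and write $|g|=d(1,g)$.

Let $B$ be the standard Borel subgroup, $\alpha_k$ the simple roots, and $\omega_k$ the fundamental weights. Define $Y_0$ by $\alpha_k(Y_0)=1$ for all $k$, and put $a_s=\exp(sY_0)$. Fix a principal $\PSL_2(\R)<G$ in which $a_s$ is the unit speed geodesic flow. By Kostant's theorem, $\mathfrak g$ is a sum of non-trivial irreducible representations of this subgroup. Put $e_k=\omega_k(Y_0)$. For $\SL_n$ this is $k(n-k)/2$. The tables of root systems show that, outside types $A_1$ and $A_2$,
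\begin{equation}\label{e}
e_k\ge 3/2 .
\end{equation}

\subsection{Good planes}
Tile $\HH$ by regular right-angled hexagons. The lines of the tiling form two families of disjoint geodesics. We call the lines of one family \emph{rims}, the edges on them \emph{sides}, and all other edges \emph{rungs}. A \emph{row} is the convex set formed by the hexagons along one bank of a rim. Give the regions between the rims alternating signs, and orient each rim with the positive region on its left.

Identify $\PSL_2(\R)$ with $T^1\HH$ so that $1$ is the tangent vector at the midpoint of a side. The subgroup $\Lambda$ preserving the tiling, the rims and the signs is cocompact and acts simply transitively on sides. We identify it with the set of sides, and measure distances between midpoints. We have
\[
\Lambda=\langle a,t_+,t_-\mid t_\pm^3=(t_\pm a^{-1})^2=1\rangle ,
\]
where $a=a_s$ with $s$ the side length. The side after $\lambda$ on its rim is $\lambda a$. The hexagon of sign $\pm$ on $\lambda$ has sides $\lambda,\lambda t_\pm,\lambda t_\pm^2$. We often suppress the sign. A rung joins the end of $\lambda$ to the start of $\lambda t$, and the hexagon across this rung has $\lambda ta^{-1}$ and $\lambda a$ among its sides.

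A \emph{plane} is a map $f\colon\Lambda\to G$. Its \emph{error} at $\lambda$ is the maximum of $d(f(\lambda)s,f(\lambda s))$ over $s\in\{a,t_+,t_-\}$. It is \emph{$\epsilon$-good} if all errors are at most $\epsilon$.

\subsection{Loops and assemblies}
A \emph{system of loops} is a free $\Gamma$-set $I$ with finitely many orbits, together with an equivariant bijection $T\colon I\to I$ and an equivariant map $i\mapsto x_i\in G$. Elements of $I$ are \emph{positions}, and cycles of $T$ on $\Gamma\backslash I$ are \emph{loops}. If $i$ lies over a loop of length $\ell$, then $T^\ell i=\gamma i$ for some $\gamma\in\Gamma$, the \emph{holonomy}. The error of the \emph{step} from $i$ to $Ti$ is $d(x_ia,x_{Ti})$. We fix a small $\epsilon$ and require all steps to have error at most $\epsilon$.

Given a sign, the error of a pair of frames $(x,y)$ is $d(xt,y)$. The error of $(x,y,z)$ is the largest error of $(x,y)$, $(y,z)$ and $(z,x)$. A \emph{face} is a triple of positions whose frames have error at most $\epsilon$. Crossing a rung corresponds to the involution
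\[
(i,j)^*=(T^{-1}j,Ti).
\]
An \emph{assembly} is a pair of non-negative functions $n_\pm$ on the faces of the two signs, not both zero, that are invariant under $\Gamma$ and cyclic permutation and satisfy
\begin{equation}\label{balance}
n_\pm(i,j)=n_\pm((i,j)^*),\qquad n_+(i)=n_-(i).
\end{equation}
Here omitted variables are summed over.

\begin{lemma}\label{glue}
If a system of loops has an assembly, then there are a torsion-free finite index subgroup $\Lambda'<\Lambda$, a homomorphism $\rho\colon\Lambda'\to\Gamma$, and a $\rho$-equivariant $\epsilon$-good plane. The image of $\rho$ contains a positive power of the holonomy of a loop.
\end{lemma}

\begin{proof}
Modulo $\Gamma$, \eqref{balance} is a finite integral linear system, so we may take $n_\pm$ integral. Let $\mathcal F_\pm$ consist of $n_\pm(i,j,k)$ copies of each face $(i,j,k)$, and let $p\colon\mathcal F_\pm\to I$ be the first coordinate. Let $t$ act on the right by $(i,j,k)t=(j,k,i)$.

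No pair in a face has $(i,j)^*=\gamma(i,j)$, since this would give $\gamma^2=1$, so $\gamma=1$ and $j=Ti$. Hence there is an equivariant involution $\iota$ taking faces that begin with $(i,j)$ to faces that begin with $(i,j)^*$. Setting $a=\iota t$ gives an action of $\Lambda_0=\langle a,t\mid t^3,(ta^{-1})^2\rangle$ with $p(\omega a)=Tp(\omega)$.

Choose a finite quotient of $\Lambda_0$ through which it acts on both $\Gamma\backslash\mathcal F_\pm$, and replace each $\mathcal F_\pm$ by its product with this quotient. Now all cycles of $a$ on $\Gamma\backslash\mathcal F_\pm$ have the same length. By \eqref{balance}, the number of them over a given loop does not depend on the sign. So there is a bijection $\Gamma\backslash\mathcal F_+\to\Gamma\backslash\mathcal F_-$ commuting with $a$ and $p$. It lifts to an equivariant bijection $\mathcal F_+\to\mathcal F_-$ with the same property.

Identifying the two sets gives an action of $\Lambda$ commuting with $\Gamma$. Pick $\omega$ and put $f(\lambda)=x_{p(\omega\lambda)}$. Take $\Lambda'$ inside the stabilizer of $\Gamma\omega$, and define $\rho$ by $\omega\lambda=\rho(\lambda)\omega$. The last claim follows by considering a power of $a$.
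\end{proof}

\subsection{Good is Hitchin} The following is proved in the appendix.

\begin{theorem}\label{hitchin}
For small enough $\epsilon$, depending only on $G$, the following holds. If $\Lambda'<\Lambda$ is torsion-free of finite index and $\rho\colon\Lambda'\to G$ has an equivariant $\epsilon$-good plane, then $\rho$ is Hitchin.
\end{theorem}

\section{Heights, mixing and weights}\label{S:mix}

\subsection{Height}
Let $V_k$ be the representation with highest weight $\omega_k$, with its standard integral form and Euclidean norm, and let $v_k$ be a primitive highest weight vector. The group $G$ acts on $V_k$ up to sign. For $v\in\GG(\Z)v_k$ put $h_v(x)=-e_k^{-1}\log\|x^{-1}v\|$. The \emph{height} $h(x)$ is the maximum of $0$ and all the $h_v(x)$. These functions are uniformly Lipschitz on $G$, and $h$ descends to $X$.

\begin{lemma}\label{height}
The height is finite and proper on $X$, and has the following properties.
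\begin{enumerate}
\item For each $b$ there is $h_*(b)$ such that, if $h(x)\ge h_*(b)$, then for each $k$ at most one pair $\pm v\in\GG(\Z)v_k$ has $h_v(x)\ge h(x)-b$.
\item There is $\beta>3$ with $\int_Xe^{\beta h}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reduction theory \cite{Bor}, after translating by $\GG(\Z)$ we have $x=n\exp(Y)\kappa$. Here $n$ lies in a bounded subset of the unipotent radical of $B$, $\kappa$ lies in the maximal compact subgroup, and all $\alpha_k(Y)\ge-C$. Thus $\|x^{-1}v\|$ is comparable to $\|\exp(-Y)v\|$. If $v\ne\pm v_k$, then $v$ has a non-zero integer coordinate of weight at most $\omega_k-\alpha_k$. So
\[
e_kh_{v_k}(x)=\omega_k(Y)+O(1),\qquad e_kh_v(x)\le\omega_k(Y)-\alpha_k(Y)+O(1).
\]
Hence $h(x)=\max_k\omega_k(Y)/e_k+O(1)$, which is proper.

Write $\alpha_k=\sum_jA_{kj}\omega_j$. Then $A_{kk}=2$, the other $A_{kj}$ are non-positive, and $\sum_jA_{kj}e_j=1$. If $h_v(x)\ge h(x)-b$, then $\omega_k(Y)\ge e_k(h(x)-b)-O(1)$, and so $\alpha_k(Y)\ge h(x)-2e_kb-O(1)$. For large $h(x)$ this forces $v=\pm v_k$.

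In these coordinates Haar measure has density $\exp(-2\sum_j\omega_j(Y))$. The root system is irreducible, so each $\omega_j(Y)\ge\delta\|Y\|-O(1)$ for some $\delta>0$. Since the rank is at least two, \eqref{e} gives $2\sum_j\omega_j(Y)\ge3h(x)+2\delta\|Y\|-O(1)$. This proves (2).
\end{proof}

Fix $1/\beta<c<c'<1/3$. The \emph{cost} of a finite family of frames is the sum of $e^{h/c}$ over the family.

\subsection{Closing and returning}
Call $\gamma\in\Gamma$ \emph{generic} if each of its non-zero powers generates a Zariski dense subgroup of a maximal torus. Prasad and Rapinchuk show that some coset $\Gamma_0\gamma_0$ of a finite index normal subgroup of $\Gamma$ consists of regular semisimple elements whose tori have no non-trivial proper $\Q$-subtorus \cite{PR}. As $\Gamma$ is torsion-free, these elements are generic.

\begin{lemma}\label{close}
For all $\eta>0$ and $b$ there is $\ell$ with the following property. If $x,x'\in G$ have height at most $b$, then $x'$ can be joined to $\gamma x$, for some generic $\gamma$, by $\ell$ steps of error at most $\eta$.
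\end{lemma}

\begin{proof}
The points $\Gamma_0x'a$ and $\Gamma_0\gamma_0x$ lie in a fixed compact subset of $\Gamma_0\backslash G$. Cover it by finitely many balls of diameter $\eta$. By mixing, some power of $a$ takes each ball to a set that meets all of them.
\end{proof}

Fix a compact set $K\subset X$ with non-empty interior. For $x\in K$ let $\tau_L(x)$ be the time of the $L$-th return of $xa^s$ to $K$. The return map preserves Haar measure on $K$, and Kac's formula gives
\begin{equation}\label{kac}
\int_K\ \sum_{0\le s<\tau_L(x)}F(xa^s)\,dx=L\int_XF .
\end{equation}

\begin{lemma}\label{return}
The function $\tau_L^2\sum_{s<\tau_L}e^{h(xa^s)/c}$ is integrable on $K$.
\end{lemma}

\begin{proof}
We use exponential mixing of all orders \cite{BEG}: for $F_1,\dots,F_q\in C_c^\infty(X)$ and times $s_i$ at least $m$ apart,
\[
\int\prod_i F_i(xa^{s_i})\,dx=\prod_i\int F_i+O(e^{-\delta m}),
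\]
where $\delta>0$ depends on $q$. Take a bump function $F\ge0$ supported in $K$. Expanding shows that the $2q$-th moment of $\sum_{i=1}^m(F(xa^{im})-\int F)$ is $O(m^q)$. So the set of points avoiding $K$ at times $1,\dots,m^2$ has volume $O(m^{-q})$ for every $q$. Hence $\tau_1$, and therefore $\tau_L$, has all moments. By Lemma \ref{height}, $e^{h/c}\in L^p$ for some $p>1$. Apply H\"older's inequality to each $e^{h(xa^s)/c}\cdot\tau_L^2\mathbf 1_{\tau_L>s}$ and sum over $s$.
\end{proof}

\subsection{A balanced weight on hexagons}

\begin{lemma}\label{weight}
For each sign and each $\epsilon_1>0$ there is a continuous function $H\ge0$ on $G^3$ with the following properties. It is invariant under $G$ and under cyclic permutation, supported on triples of error at most $\epsilon_1$, and positive at $(1,t,t^2)$. Its marginal $\bar H(x,y)=\int H(x,y,z)\,dz$ satisfies
\[
\bar H(x,y)=\bar H(ya^{-1},xa),\qquad \int\bar H(x,y)\,dy=1 .
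\]
\end{lemma}

\begin{proof}
Let $\langle a,t\rangle\cong\Z/2*\Z/3$ act on the $24$ oriented edges $\omega$ of a cube, with $t$ rotating about the initial vertex and $\iota=ta^{-1}$ reversing the edge. The families $g_\omega\in G$ with $g_{\omega\iota}=ag_\omega^{-1}a$ form a copy of $G^{12}$. Let $M$ be the subset on which $g_\omega g_{\omega t}g_{\omega t^2}=1$ at every vertex. It contains the constant family $t$.

Put $g_\omega=\exp(U_\omega)t$. Then $U_{\omega\iota}=-\Ad(\iota)U_\omega$, and the product at a vertex has linear part $U_\omega+\Ad(t)U_{\omega t}+\Ad(t^2)U_{\omega t^2}$. This is the boundary operator of the cube graph with twisted coefficients $\mathfrak g$.

Deleting a vertex and its edges leaves a connected graph of rank three. Its holonomy is a non-abelian free Fuchsian group, so it is Zariski dense in $\PSL_2(\R)$ and has no coinvariants in $\mathfrak g$. The boundary operator of the smaller graph is therefore onto. It follows that the three variables at one vertex, together with the products at the other seven, define a submersion. So $M$ is a manifold near the constant family, and each map $(g_\omega,g_\omega g_{\omega t})\colon M\to G^2$ is a submersion there.

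Take a smooth probability measure on $M$ with small support, positive at the constant family, and choose $\omega$ uniformly. Let $H(1,\cdot,\cdot)$ be the density of $(g_\omega,g_\omega g_{\omega t})$. Since $G$ is unimodular, the two symmetries follow on replacing $\omega$ by $\omega t$ and by $\omega\iota$.
\end{proof}

\section{Umbrellas in higher rank}\label{S:umb}

A \emph{straight spine} is a set $A=\{a^s:0\le s\le m\}\subset\Lambda$ with prescribed frames $f(a^s)=xa^s$. A \emph{bent spine} contains in addition the sides $ta^{-s}$, $0\le s\le m'$, with frames $f(ta^{-s})=ya^{-s}$. Let $S(A)$ be the cost of the prescribed frames, and let $\lambda_A$ denote a point of $A$ nearest to $\lambda$.

\begin{theorem}\label{umbrella}
For each small $\epsilon$ there is $\epsilon_1\in(0,\epsilon)$, and for each $\eta>0$ there are $r_1$ and $h_T$, such that the following holds. Let $A$ be a straight spine, or a bent spine with $d(xt,y)\le\epsilon_1$. Then its frames extend to an $\epsilon$-good plane $f$ such that
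\begin{enumerate}
\item the error of $f$ is at most $\eta$, except within distance $r_1$ of $1$ in the bent case, and
\item $h(f(\lambda))\le h_T+\max\bigl(0,\ h(f(\lambda_A))-c\,d(\lambda,\lambda_A)\bigr)$ for all $\lambda$.
\end{enumerate}
\end{theorem}

\subsection{Limit curves}
Extend a plane to $\PSL_2(\R)$ by $f(\lambda g)=f(\lambda)g$, for $g$ in a fixed bounded fundamental domain containing $1$. Write $z^+\in\partial\HH$ for the forward endpoint of $z\in\PSL_2(\R)$, and define $\xi_0\colon\partial\HH\to G/B$ by $\xi_0(z^+)=zB$.

The eigenvalues of $Y_0$ on $V_k$ are $-e_k,-e_k+1,\dots,e_k$. Let $V_k'$ be the sum of all eigenspaces but the lowest two. It is $B$-invariant, so each flag $gB$ determines a subspace $V_k'(gB)=gV_k'$. The next lemma is proved in the appendix.

\begin{lemma}\label{limit}
There is $\epsilon_0$ such that every $\epsilon$-good plane with $\epsilon\le\epsilon_0$ has a \emph{limit curve} $\xi\colon\partial\HH\to G/B$, given by $\xi(z^+)=\lim_{s\to\infty}f(za_s)B$. For all $z$ and all $s\ge0$ it has the following properties, with constants depending only on $G$ and $c'$.
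\begin{enumerate}
\item The map $\zeta\mapsto f(z)^{-1}\xi(z\zeta)$ is $C\epsilon$-close to $\xi_0$ and uniformly $3/4$-H\"older.
\item If $u$ lies in the unipotent radical of the stabilizer of $\xi(z^+)$, and $|f(z)^{-1}uf(z)|=\delta\le1$, then $|f(za_s)^{-1}uf(za_s)|\le C\delta e^{-s/2}$.
\item For $v\in V_k$,
\[
\|f(za_s)^{-1}v\|\ge C^{-1}e^{c'e_ks}\dist\bigl(f(z)^{-1}v,\ V_k'(f(z)^{-1}\xi(z^+))\bigr).
\]
\end{enumerate}
\end{lemma}

\subsection{Tilting}
The \emph{inner} and \emph{outer sectors} of $z\in T^1\HH$ are the unions of the rays from its base point that make angle at most $\pi/4$ and $\pi/3$ with $z$. We decrease $\epsilon_0$ as needed.

\begin{lemma}\label{tilt}
Let $f$ be $\epsilon_0/2$-good, and let $\gamma\in G$ be such that $\delta=|f(z)^{-1}\gamma f(z)|$ is sufficiently small. There is a plane $f'$ equal to $\gamma f$ on the inner sector of $z$ and to $f$ off the outer sector. Its error at $\lambda$ exceeds that of $f$ by at most $C\delta e^{-d(z,\lambda)/2}$. After translation by $f(z)^{-1}$, the two limit curves are $C\delta$-close, and they agree off the boundary arc of the outer sector.
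\end{lemma}

\begin{proof}
Let $\mathfrak u_\zeta$ be the nilradical of the stabilizer of $\xi_0(\zeta)$. By analyticity, the span of the $\mathfrak u_\zeta$ over any arc equals their span over the circle. This span is $\PSL_2(\R)$-invariant and contains the highest vector of each irreducible summand of $\mathfrak g$, so it is $\mathfrak g$.

Consider one of the two wedges between the inner and outer sectors. Choose rays in it at fixed angles, ordered from the outside in, with endpoints $\zeta_1,\dots,\zeta_q$ such that $\sum\mathfrak u_{\zeta_j}=\mathfrak g$. By Lemma \ref{limit}(1) and the implicit function theorem, $\gamma=u_1\cdots u_q$, where $u_j$ is in the unipotent radical at $\xi(\zeta_j)$ and $|f(z)^{-1}u_jf(z)|\le C\delta$. Put $f'=u_1\cdots u_jf$ between the $j$-th ray and the next. Do the same in the other wedge.

This multiplies $f(\lambda)^{-1}f(\lambda s)$ on the left by factors $f(\lambda)^{-1}u_j^{\pm1}f(\lambda)$, coming from rays that pass within bounded distance of $\lambda$. Lemma \ref{limit}(2) gives the bound on the error. The new limit curve is obtained from the old by applying the partial products $u_1\cdots u_j$, which gives the last claim.
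\end{proof}

For $v$ in the $G$-orbit of $\pm v_k$, let $\mathcal B(v)=\{\xi\in G/B: v\in V_k'(\xi)\}$. These are the flags for which Lemma \ref{limit}(3) says nothing.

\begin{lemma}\label{avoid}
For every $\delta>0$ and every bound on the H\"older constant there is $\kappa>0$ with the following property. Given a $3/4$-H\"older map of the circle to $G/B$, and at most one such vector $v$ for each $k$, some $g$ with $|g|\le\delta$ moves the curve to distance at least $\kappa$ from all the sets $\mathcal B(v)$.
\end{lemma}

\begin{proof}
The orbit of the line $\R v_k$ is a union of Bruhat cells, indexed by the Weyl translates of $\omega_k$. The vectors in a cell have non-zero component in the corresponding weight space. The open cell corresponds to the lowest weight. Since $\omega_k$ is fundamental, there is one cell of codimension one, and it corresponds to the lowest weight plus a simple root. Neither cell meets $V_k'$. So $\mathcal B(v_k)$ is an algebraic subset of codimension at least two. Every $\mathcal B(v)$ is a translate of it by the maximal compact subgroup.

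For a fixed flag, the elements $|g|\le1$ that bring it within $C\kappa$ of $\mathcal B(v)$ therefore have volume $O(\kappa^2)$. The curve is covered by $O(\kappa^{-4/3})$ balls of radius $\kappa$. So the excluded $g$ have volume $O(\kappa^{2/3})$.
\end{proof}

\subsection{Building the umbrella}
\begin{proof}[Proof of Theorem \ref{umbrella}]
Assume $\epsilon\le\epsilon_0/2$ and $\eta\le\epsilon$.

\head{Step 1 (Fit the spine).} Start with $f(\lambda)=x\lambda$. In the bent case, apply Lemma \ref{tilt} with $\gamma=yt^{-1}x^{-1}$ to a sector pointing backward along the rim of $t$. Base it a fixed distance along that rim, so that it misses the rim of $1$. Then correct by hand the boundedly many remaining values on $A$. For suitable $\epsilon_1$ and $r_1$, the errors are at most $\epsilon/2$, and at most $\eta/2$ beyond distance $r_1$.

\head{Step 2 (Choose where to tilt).} Let $R\ge 1$ be a large constant, chosen in Step 4. \emph{Level $l$} is the curve at distance $1+lR$ from the convex hull of the midpoints of $A$, for $l\ge0$. On each level choose a maximal $1/10$-separated set, and take the outward normals $z$ at its points.

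By convexity, the outer sectors of these normals lie outside the level. Moreover, two such sectors on one level are more than $20$ apart once their base points are a universal distance apart. So we can color the normals with a universal number $q$ of colors, in such a way that sectors of one level and one color are more than $20$ apart.

We apply Lemma \ref{tilt} at these normals, level by level, and within a level color by color. For color $j$ the tilt is $\gamma=x_zgx_z^{-1}$ with $|g|\le\delta_j$, where $\delta_1\ge\dots\ge\delta_q$ and $x_z$ is the value of $f(z)$ before work on this level begins. All later values of $f(z)$ are a bounded distance from $x_z$, since the planes are good and agree at some side a bounded distance from $z$.

Each value of $f$ changes finitely often, and the values on $A$ never change. The error at $\lambda$ is affected by at most one tilt of each level and color. The decay in Lemma \ref{tilt} makes the sum over levels geometric, so the total increase is at most $C\delta_1$. We choose $\delta_1$ to make this at most $\eta/2$. Then all the planes are $\epsilon$-good, and (1) holds.

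\head{Step 3 (Choose how to tilt).} Let $b$ be a large multiple of $R$. If $h(x_z)<h_*(b)$, take $g=1$. Otherwise call $v$ \emph{dangerous} at $z$ if $h_v(x_z)\ge h(x_z)-b$. By Lemma \ref{height} there is at most one dangerous pair $\pm v$ for each $k$. Use Lemma \ref{avoid} to choose $g$ so that, on the boundary arc of the inner sector, the new curve $x_z^{-1}\xi$ is at distance at least $\kappa_j$ from $\mathcal B(x_z^{-1}v)$ for every dangerous $v$. Here $\kappa_j$ depends only on $\delta_j$.

The later tilts on this level that affect this arc are based a bounded distance from $z$. Together they move it by at most $C\delta_{j+1}$. Choose $\delta_{j+1}$ so that this is at most $\kappa_j/2$. None of the numbers $\delta_j,\kappa_j$ depends on $R$.

\head{Step 4 (Estimate the height).} Consider the plane just after level $l$ is finished. Let $p'$ lie on level $l+1$, let $p$ be its projection to level $l$, and let $z$ be a chosen normal based within $1/10$ of $p$. The levels have curvature at most $\coth1$, so $p'$ is in the inner sector of $z$.

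Write $h(p)$ for the height of $f$ at a vector based at $p$. Up to a bounded error, this depends neither on the vector nor on the tilts made on the level of $p$ and beyond. Suppose $h(x_z)\ge h_*(b)$. By Step 3, compactness, and Lemma \ref{limit}(3) applied to the ray through $p'$, each dangerous $v$ has
\[
h_v(p')\le h(p)-c'R+C_1,
\]
where $C_1$ does not depend on $R$. Every other $v$ has $h_v(p')\le h(p)-b+C_2R$. So for large $R$ and $b/R$, whatever the value of $h(x_z)$, the final plane satisfies
\[
h(p')\le\max\bigl(h_*(b)+C_3R,\ h(p)-cR\bigr).
\]
Iterating along the normal rays gives (2), because the convex hull of $A$ lies in a bounded neighborhood of $A$.
\end{proof}

\subsection{Trimming the umbrella}
We need only a finite part of this plane. For a straight spine and a sign, let $\Omega$ be the half-plane on that bank of its rim. For a bent spine, let $\Omega$ be the convex region bounded by the rung from $1$ to $t$, which we call the \emph{root}, and by the two half-rims $\{a^s\}_{s\ge1}$ and $\{ta^{-s}\}_{s\ge1}$. The \emph{tips} of $A$ are $1,a^m$ in the first case and $a^m,ta^{-m'}$ in the second. Fix an integer $r\ge r_1+1000$.

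\begin{lemma}\label{trim}
For each $h_1$ there is $h_2\ge h_1$ with the following property. Suppose the tips have height at most $h_1$, and that $m,m'\ge r$ in the bent case. Then there is a set $Z$ of at most $C\,S(A)$ hexagons in $\Omega$, with $C$ independent of $A$, such that
\begin{enumerate}
\item within distance $20$ of any hexagon of $\Omega$ not in $Z$, the plane has height at most $h_2$ and error at most $\eta$;
\item in each row, every gap between hexagons of $Z$ has length at least three;
\item the sides of $Z$ on $\partial\Omega$ belong to $A$ and are at least two steps from the tips, and in the bent case $Z$ contains the hexagon of $\Omega$ on the root.
\end{enumerate}
\end{lemma}

\begin{proof}
For each tip, consider the line of rungs that cuts off the last two sides at that tip, and the half-plane $\Pi$ beyond it. If $\lambda$ is within distance $200$ of $\Pi$, then $\lambda_A$ is a bounded distance from the tip. Hence $h(f(\lambda))\le h_2$ for a suitable $h_2\ge h_T$.

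Let $Z_0$ consist of the hexagons of $\Omega$ within distance $100$ of a side of height greater than $h_2$, and, in the bent case, those within $r_1+100$ of $1$. Then $Z_0$ avoids the interiors of the half-planes $\Pi$, so it satisfies (1) and (3). A ball of radius $s$ meets $O(e^s)$ hexagons, so Theorem \ref{umbrella}(2) gives $|Z_0|\le C\,S(A)$.

Now repeatedly fill gaps of length one or two in rows. Adjacency across rungs is a forest, so each filling joins two different components. The process therefore stops with at most $3|Z_0|$ hexagons. By convexity it stays in $\Omega$ and out of the half-planes $\Pi$.
\end{proof}

\section{Balancing and the main theorem}\label{S:match}

\subsection{The loops}\label{loops}
Fix $\epsilon$ small enough for Theorems \ref{hitchin} and \ref{umbrella}, take $\epsilon_1$ from the latter, and take $H_\pm$ from Lemma \ref{weight}. Choose $\sigma$ so that $H_\pm>0$ on all triples of error at most $\sigma$. Choose $\eta\ll\eta'\ll\eta''\ll\sigma$, where each ratio is small in terms of $G$. This determines $r$.

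Let $h_1$ bound the height of all frames that can be reached from $K$ by at most $r+2$ moves, each within $\epsilon$ of one of $a,t_+,t_-$ or inverse to such a move. Take $h_2$ from Lemma \ref{trim}. Let $h_3\ge h_2$ bound the heights along the arcs given by Lemma \ref{close} for $b=h_2$. A position is \emph{low} if its height is at most $h_3$. From now on $C$ may depend on all these choices, but on nothing chosen below.

Fix $L\ge10$, and then let $N$ be very large. Choose $N$ independent uniformly distributed points $x\in K$. For each, take the \emph{segment} $xa^s$, $-r\le s<\tau_L(x)+r$, and close it by Lemma \ref{close}. These are the \emph{main loops}. For a position $i$ in a lift of a segment, let $i^-$ and $i^+$ be the start and the end of that lift, and let $S_i$ be its cost.

Let $I_0$ be the set of positions with $0\le s<\tau_L$. Call those with $s=0$ \emph{first} and those with $s=\tau_L-1$ \emph{last}. Give each element of $I_0$ mass
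\[
\mu=\frac{\vol K}{NL}.
\]
By \eqref{kac}, the expected distribution of mass is exactly Haar measure, and the expected cost of a segment is at most $CL$. All statements below hold with probability tending to one as $N\to\infty$. Sums of $\Gamma$-invariant quantities are taken over $\Gamma$-orbits.

Modulo $\Gamma$, finitely many spines made of arcs of segments satisfy the hypotheses of Theorem \ref{umbrella} and Lemma \ref{trim}. For each, with either sign, choose $f$ and $Z$. On each rim in the interior of $\Omega$, take the sides within two steps of a side of $Z$. Each maximal run of such sides has ends of height at most $h_2$. Close its image under $f$ by Lemma \ref{close}, and call the result an \emph{auxiliary loop}. The auxiliary loops of one umbrella have total length at most $C\,S(A)$.

The main and auxiliary loops form a system $I$ in which every hexagon of every $Z$ gives a face, and all holonomies are generic.

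\begin{theorem}\label{match}
If $L$ and then $N$ are large enough, then with positive probability $I$ has an assembly.
\end{theorem}

\subsection{The obstruction}
Suppose there is no assembly. By Gordan's theorem of the alternative, some linear combination of the equations \eqref{balance} is positive on every face. So there are $\Gamma$-invariant functions $\phi^0_\pm$ on pairs, odd under $*$, and $D_+=-D_-$ on positions, such that $\psi(i,j)=\phi^0(i,j)+D(i)$ satisfies
\begin{gather}
\partial\psi(i,j,k):=\psi(i,j)+\psi(j,k)+\psi(k,i)>0\quad\text{on every face},\label{pos}\\
\psi(i,j)+\psi(T^{-1}j,Ti)=D(i)+D(T^{-1}j).\label{odd}
\end{gather}
The next lemma specifies a compact set $K'\subset X$, independent of $L$ and $N$. Put
\[
E=\sum_\pm\mu^3\sum H_\pm(x_i,x_j,x_k)\,\partial\psi_\pm(i,j,k),
\]
summing over the triples in $I_0$ that lie on three different loops or lie over $K'$. Then $E>0$. We will bound $\psi$ in terms of $E$, and deduce that $E\le E/2$.

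\subsection{The obstruction in the thick part}
Fix a sign, and a compact set $K_1\subset X$ containing all frames within three moves of a frame of height at most $h_3$.

\begin{lemma}\label{thick}
For suitable $K'$ there is a $\Gamma$-invariant function $u$ on $I_0$ such that, with $D'(k)=D(k)+u(Tk)-u(k)$,
\[
\mu^2\sum|\psi(i,j)-u(i)+u(j)|\le CE,\qquad \mu\sum|D'(k)|\le CE .
\]
The first sum is over pairs in $I_0$ over $K_1$ of error at most $\eta''$. The second is over $k\in I_0$ over $K_1$ that are not last.
\end{lemma}

\begin{proof}
Choose a locally finite partition of $G$ into cells of positive volume and diameter at most $\eta$, permuted freely by $\Gamma$. The argument uses finitely many orbits of cells, chosen independently of $L$, $N$ and $\psi$, and we let $K'$ contain them. For large $N$, each of these cells has mass at most twice its volume. Its positions that are neither first nor last have mass at least half its volume.

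Writing a cell in place of a position means averaging over the elements of $I_0$ in it. We write $\equiv$ when the mean absolute difference, over the cells in question, is at most $CE$. Call a triple of cells \emph{close} if it contains a triple of error at most $\sigma/2$. Then $H$ is bounded below on it, so \eqref{pos} gives $\partial\psi\equiv0$.

For each cell $Q$ choose equivariantly a cell $Q'$ meeting $Qt$. For $i\in Q$ put $u_0(i)=\psi(i,Q')-\psi(Q,Q')$. Suppose $(Q_1,Q_2)$ contains a pair of error at most $\eta''$, and let $Q_3$ meet $Q_1t^2$. Let $i\in Q_1$ and $j\in Q_2$. The close triple $(Q_1,Q_1',Q_3)$ shows that $\psi(Q_3,i)\equiv-u_0(i)+\text{const}$. The triples $(Q_1,Q_2,Q_3)$ and $(Q_1,Q_2,Q_2')$ show that $\psi(j,Q_3)\equiv u_0(j)+\text{const}$. Since $\psi(i,j)\equiv-\psi(j,Q_3)-\psi(Q_3,i)$, and $u_0$ has mean zero on each cell,
\begin{equation}\label{cells}
\psi(i,j)\equiv u_0(i)-u_0(j)+\psi(Q_1,Q_2).
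\end{equation}

To treat the last term, let $\chi$ be any $\Gamma$-invariant function on pairs of cells with $\partial\chi=0$ on all close triples. View it as a function on $G^2$. Suppose $d(x,x')\le\eta$, and that $y,z$ are within $O(\eta'')$ of $xt,xt^2$. Then
\[
\chi(x,y)-\chi(x',y)=\chi(z,x')-\chi(z,x).
\]
So this quantity $\theta(x,x')$ depends on neither $y$ nor $z$, and it is additive on triples of diameter at most $\eta$. Summing it along paths gives a homomorphism $\pi_1X\to\R$. This vanishes, because $\pi_1X$ is a lattice in the universal cover of $G$, which has property (T) \cite[Section 1.7]{BHV}. Thus $\theta(x,x')=u_1(x)-u_1(x')$ for an invariant function $u_1$, which is constant on cells. Now $\chi(x,y)-u_1(x)+u_1(y)$ is locally constant on the connected set of pairs of error at most $\eta''$. The triple $(1,t,t^2)$ shows that the constant is zero.

Consider the finite graph whose vertices are the orbits of cells meeting a given compact set, and whose edges are the orbits of pairs $(Q_1,Q_2)$ as above. We have shown that summation around a cycle of this graph annihilates every solution $\chi$. By linear algebra, it is then a finite linear combination of the functionals $\partial\chi(Q_1,Q_2,Q_3)$ of close triples. Apply this to a basis of cycles. The function $\psi(Q_1,Q_2)$ has periods $O(E)$, so it is within $CE$ of a coboundary. With \eqref{cells} this proves the first estimate, over any compact set fixed in advance.

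We use it over a large neighborhood of $K_1$. By \eqref{odd} it gives $D'(i)+D'(k)\equiv0$ when neither position is last and $x_k$ is within $\eta'$ of $x_ita^{-1}$. Hence $D'(i)\equiv D'(i')$ for $i,i'$ in equal or adjacent cells. Following a chain of cells from $x_i$ to $x_ita^{-1}$ gives $D'(i)\equiv D'(k)$. Therefore $D'\equiv0$.
\end{proof}

These estimates hold on average. Positivity turns them into one-sided estimates at every low position, including auxiliary ones. Choose $P_+=-P_-$ on $I$ with $P(Ti)-P(i)=D(i)$. This is possible because the orbits of $T$ are infinite. Put
\[
\phi(i,j)=\psi(i,j)+P(i)-P(j).
\]
Then $\phi$ is odd under $*$ and $\partial\phi=\partial\psi$, although $\phi$ need not be $\Gamma$-invariant. Call a step \emph{quiet} if it joins low positions and has error at most $\eta$.

\begin{lemma}\label{collar}
There are functions $\Phi_\pm$ on low positions, with $\Phi_\pm-P_\pm$ invariant under $\Gamma$, such that the following hold.
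\begin{enumerate}
\item If the step from $i$ to $Ti$ is quiet, then $\Phi(i)\le\Phi(Ti)+CE$.
\item If $(i,j)$ has error at most $\eta$, and the steps into $i$ and out of $j$ are quiet, then $\phi(i,j)\ge\Phi(T^{-1}i)-\Phi(Tj)-CE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $2\kappa$ be the least volume of a cell meeting $K_1$. A set $U\subset I_0$ is \emph{admissible} for a low position $i$ if it has mass at least $\kappa$, contains no first position, and has all its frames within $\eta'$ of $x_it$. Let $F_U(i)$ be the average of $\psi(i,j)+u(j)$ over $j\in U$. Let $F(i)$ be the minimum of $F_U(i)$ over admissible $U$, and put $\Phi=F+P$.

Suppose the step out of $i$ is quiet. Let $U$ be admissible for $i$, and let $U'$ realize $F(Ti)$. For $j\in U$, $j'\in U'$ and $k=T^{-1}j$, the triple $(Ti,j',k)$ has error at most $\eta''$. By \eqref{pos} and \eqref{odd},
\begin{multline*}
\psi(i,j)+u(j)<D(i)+[\psi(Ti,j')+u(j')]\\+[\psi(j',k)-u(j')+u(k)]+D'(k).
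\end{multline*}
Averaging and using Lemma \ref{thick} gives
\begin{equation}\label{FU}
F_U(i)\le D(i)+F(Ti)+CE .
\end{equation}
This proves (1).

For (2), let $U$ consist of the elements of $I_0$ in the cell of $x_jt$ that are neither first nor last. Then $U$ is admissible for $j$. Since $t^2a=a^{-1}t$, the set $TU$ is admissible for $T^{-1}i$. For $k\in U$, the face $(i,j,k)$ gives
\[
\psi(i,j)>-[\psi(j,k)+u(k)]+[\psi(T^{-1}i,Tk)+u(Tk)]-D(T^{-1}i)-D'(k).
\]
Averaging and applying \eqref{FU} at $j$, we get
\[
\psi(i,j)\ge F(T^{-1}i)-D(T^{-1}i)-F(Tj)-D(j)-CE.
\]
Add $P(i)-P(j)$ to both sides.
\end{proof}

Going once around a loop changes $\Phi_\pm$ by the sum of $D_\pm$ over the loop. We call this its \emph{period}. The two periods of a loop add up to zero.

\subsection{The obstruction in the cusp}

\begin{lemma}\label{cusp}
Let $A$ be one of the spines of Section \ref{loops}.
\begin{enumerate}
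\item If $A$ is straight and runs from $i$ to $i'$, then $\Phi(i)\le\Phi(i')+CE\,S(A)$.
\item If $A$ is bent, and runs forward from $i$ to $i'$ and backward from $j$ to $j'$, then $\phi(i,j)\le\Phi(i')-\Phi(j')+CE\,S(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sum $\partial\phi$ over the hexagons of $Z$, each with its own sign. The sum is non-negative, and interior rungs cancel. In the bent case the root contributes $-\phi(i,j)$. Any other boundary rung contributes a term $\phi(k,l)$. By Lemmas \ref{trim}(1) and \ref{collar}(2),
\[
\phi(k,l)=-\phi(T^{-1}l,Tk)\le\Phi(T^2k)-\Phi(T^{-2}l)+CE .
\]
Collect these terms by rows. A maximal run of $Z$ in a row, from position $l$ to position $k$, receives $\Phi(T^2k)-\Phi(T^{-2}l)$. The only exception is that an end at the root receives nothing.

Suppose one run ends at $k$ and the next begins at $l$. The gap has length at least three, so $T^2k$ does not come after $T^{-2}l$. The steps between them are quiet. By Lemma \ref{collar}(1), $\Phi(T^2k)-\Phi(T^{-2}l)$ is at most $CE$ times the length of the gap.

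Apply this to one bank of an auxiliary loop of length $\ell$, including the gap that contains its closing arc. The terms received by that bank add up to at most its period plus $CE\ell$. This is also true if the bank has no hexagons of $Z$, because then every step of the loop is quiet. Adding the two banks cancels the periods. So the auxiliary loops contribute at most $CE\,S(A)$ in all.

On the spine, treat the gaps in the same way, and also move the outermost terms to the tips, which is possible by Lemma \ref{trim}(3). Up to $CE\,S(A)$, what remains is $\Phi(i')-\Phi(i)$ in the straight case, and $\Phi(i')-\Phi(j')$ in the bent case. If a straight spine bounds no hexagon of $Z$, then all its steps are quiet and (1) is immediate.
\end{proof}

For positions on segments, define
\[
\Phi^\circ(i)=\Phi(i)-\Phi(i^-),\qquad\phi^\circ(i,j)=\phi(i,j)-\Phi(i^-)+\Phi(j^-),
\]
the first only for low $i$. These functions are $\Gamma$-invariant. Also $\phi^\circ$ is odd, and $\partial\phi^\circ=\partial\psi$.

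\begin{corollary}\label{bounds}
The following hold for every segment.
\begin{enumerate}
\item $\Phi^\circ_+(i^+)+\Phi^\circ_-(i^+)\le CE$.
\item The total variation of $\Phi^\circ$, over the positions of height at most $h_1$ in the segment of $i$, is at most $CES_i$.
\item If $i,j\in I_0$ and $\bar H(x_i,x_j)>0$, then $|\phi^\circ(i,j)|\le CE(S_i+S_j)$.
\item If moreover $i$ is last or $j$ is first, then
\[
\phi^\circ(i,j)\le\Phi^\circ(T^ri)-\Phi^\circ(T^{-r}j)+CE .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma \ref{collar}(1) along the closing arc and add the two signs. By Lemma \ref{cusp}(1), the negative increments in (2) total at most $CES_i$ for each sign. With (1) this gives $|\Phi^\circ_\pm(i^+)|\le CES_i$, and (2) follows. The upper bound in (3) is Lemma \ref{cusp}(2) with tips $i^+$ and $j^-$. The lower bound is the same estimate for $(i,j)^*$. For (4), use the tips $T^ri$ and $T^{-r}j$. This spine has bounded length and height at most $h_1$, so its cost is bounded.
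\end{proof}

\subsection{Constructing a Hitchin surface}

\begin{proof}[Proof of Theorem \ref{match}]
Write $o(E)$ for a quantity bounded by $E$ times a random variable that does not depend on $\psi$ and tends to zero in probability as $N\to\infty$, with $L$ fixed.

By Corollary \ref{bounds}(3) and Lemma \ref{return}, the triples over $K'$ that repeat a loop contribute $o(E)$ to $E$. Indeed they involve $O(N^2)$ choices of loops, while $\mu^3=O(N^{-3})$. From now on all sums are over positions of $I_0$ on different loops. By cyclic symmetry,
\[
E=3\sum_\pm\mu^2\sum_{i,j}\Bigl(\mu\sum_kH(x_i,x_j,x_k)\Bigr)\phi^\circ(i,j)+o(E).
\]
Given the loops of $i$ and $j$, the inner sum is $(N-2)/N$ times an average of independent identically distributed variables, with mean $\bar H(x_i,x_j)$ by \eqref{kac}. Its expected absolute deviation from $\bar H$ tends to zero and is at most $2\bar H$. By Corollary \ref{bounds}(3), Lemma \ref{return} and dominated convergence,
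\begin{equation}\label{E}
E=3\sum_\pm\mu^2\sum_{i,j}\bar H(x_i,x_j)\,\phi^\circ(i,j)+o(E).
\end{equation}

Segments are exact orbits of $a$. So by Lemma \ref{weight} the terms of $(i,j)$ and $(i,j)^*$ cancel exactly. The terms that remain are those with $i$ last or $j$ first. Those with both properties lie over a fixed compact set. By Corollary \ref{bounds}(3), their absolute values total at most $CE\mu^2N\cdot NL\le CE/L$, so we may count them twice. Now apply Corollary \ref{bounds}(4), noting that $T^ri=i^+$ for last $i$ and $\Phi^\circ(T^{-r}j)=0$ for first $j$. For each sign, the sum in \eqref{E} is at most
\[
\mu^2\sum_{i\text{ last},\ j}\bar H\cdot\bigl(\Phi^\circ(i^+)-\Phi^\circ(T^{-r}j)\bigr)
+\mu^2\sum_{i,\ j\text{ first}}\bar H\cdot\Phi^\circ(T^ri)+\frac{CE}L .
\]

Let $q(x)\in[0,1]$ be the integral of $\bar H(x,y)$ over the frames $y$ above $K$. First positions are uniformly distributed in $K$, and last positions are uniformly distributed in $Ka^{-1}$. Using the symmetry of $\bar H$ for the third limit, we get
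\begin{gather*}
\mu\sum_j\bar H(x,x_j)\to1,\qquad \mu\sum_{j\text{ first}}\bar H(x,x_j)\to\frac{q(x)}L,\\
\mu\sum_{i\text{ last}}\bar H(x_i,x)\to\frac{q(xa^{-1})}L .
\end{gather*}
As before, substituting these limits costs $o(E)$, now by Corollary \ref{bounds}(2). Our bound becomes
\begin{multline*}
\mu\sum_{i\text{ last}}\Phi^\circ(i^+)
+\frac\mu L\Bigl(\sum_iq(x_i)\Phi^\circ(T^ri)-\sum_jq(x_ja^{-1})\Phi^\circ(T^{-r}j)\Bigr)\\
+\frac{CE}L+o(E).
\end{multline*}
Summed over the two signs, the first term is at most $CE\mu N\le CE/L$, by Corollary \ref{bounds}(1). In the second term, pair $i$ with $j=Ti$. This leaves two unpaired terms on each segment, and the differences $q(x_i)(\Phi^\circ(T^ri)-\Phi^\circ(T^{1-r}i))$. These are increments over intervals that overlap at most $2r$ times. By Corollary \ref{bounds}(2), each segment contributes at most $CE$ times its cost. The total cost is at most $CNL$, so the second term is also at most $CE/L$.

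Altogether $E\le CE/L+o(E)$, where $C$ does not depend on $L$. For $L>4C$ and large $N$, this contradicts $E>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\SL_3$, restrict the examples of \cite{KV,LRT} to finite index subgroups. Otherwise take $\Gamma$ inside the given subgroup. Theorem \ref{match}, Lemma \ref{glue} and Theorem \ref{hitchin} give a Hitchin representation $\rho\colon\Lambda'\to\Gamma$ of a closed surface group. Its image contains a generic element, so its Zariski closure contains a maximal torus. By the classification of Guichard and Sambarino \cite{Sa}, the Zariski closure of a Hitchin representation into a simple group is either the whole group or has smaller rank. So $\rho$ is Zariski dense.
\end{proof}

\appendix
\section{Good planes are Hitchin}

The arguments here are standard in outline; compare the treatment of Sullivan maps in \cite{KLM}. If $f$ is $\epsilon$-good and $g$ lies in a bounded subset of $\PSL_2(\R)$, then $f(z)^{-1}f(zg)$ is $O(\epsilon)$-close to $g$. We use this throughout.

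\begin{proof}[Proof of Lemma \ref{limit}]
Let $o=B\in G/B$. In exponential coordinates on the opposite unipotent group, $a_1$ is linear of norm $e^{-1}$. Fix a small closed ball $\mathcal U$ about $o$. Every element close enough to $a_1$ maps $\mathcal U$ into itself and contracts it by $e^{-3/4}$. So the sets $f(za_j)\mathcal U$, $j=0,1,\dots$, are nested and shrink to a point $\xi(z)$, and $f(z)^{-1}\xi(z)$ is $O(\epsilon)$-close to $o$.

Suppose $z'$ has the same endpoint as $z$. For all large $j$ there is $j'$ such that $(za_j)^{-1}z'a_{j'}$ lies in a fixed bounded set and fixes $o$. Hence $f(za_j)^{-1}\xi(z')\in\mathcal U$, and $\xi(z')=\xi(z)$. This defines the limit curve.

Rotating $z$ about its base point gives the first half of (1). Now suppose the visual angle between $\zeta$ and $z^+$ is at most a small constant times $e^{-j}$. By what we have just proved, $f(za_j)^{-1}\xi(\zeta)\in\mathcal U$. So $f(z)^{-1}\xi(\zeta)$ and $f(z)^{-1}\xi(z^+)$ are $Ce^{-3j/4}$-close. This is the second half.

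For (2) and (3), change each $f(z)$ on the right by an element of size $O(\epsilon)$ so that $f(z)o=\xi(z^+)$. Then $f(z)^{-1}f(za_j)$ is a product of $j$ elements of $B$, each $O(\epsilon)$-close to $a_1$. On the nilradical of $B$, the map $\Ad(a_1^{-1})$ has norm $e^{-1}$. On $V_k/V_k'$, the map $a_1^{-1}$ expands every vector by at least $e^{e_k-1}$, and $e_k-1\ge e_k/3>c'e_k$ by \eqref{e}. For small $\epsilon$, multiplying these estimates gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hitchin}]
We use the following facts about positive tuples of flags \cite{Lu,FG}.
\begin{enumerate}
\item Positivity is an open and closed condition on pairwise transverse tuples, and $\xi_0$ takes cyclically ordered tuples to positive ones.
\item Flags at the vertices of a triangulated polygon with at least four vertices form a positive tuple if the quadruple around each diagonal is positive.
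\item A representation of a closed surface group is Hitchin if there is a continuous equivariant map $\partial\HH\to G/B$ taking cyclically ordered tuples to positive ones \cite[Theorem 1.15]{FG}.
\end{enumerate}
The limit curve $\xi$ of the given plane is continuous and equivariant. The group $\PSL_2(\R)$ is transitive on pairs of distinct boundary points. So for small $\epsilon$, Lemma \ref{limit}(1) shows that $\xi$ takes distinct points to transverse flags. It also shows that $\xi$ is positive on every translate of the quadruple $(-1,0,1,\infty)$. These include the quadruples around all edges of the Farey triangulation. By (2), $\xi$ is positive on all cyclically ordered tuples of rational points. By (1) and continuity it is positive on all cyclically ordered tuples, and (3) applies.
\end{proof}

\begin{thebibliography}{ADLM}
\bibitem[Au1]{Au1} J. Audibert, \emph{Zariski-dense surface groups in non-uniform lattices of split real Lie groups}, arXiv preprint, 2022.
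\bibitem[Au2]{Au2} J. Audibert, \emph{Maximal representations in lattices of the symplectic group}, arXiv preprint, 2023.
\bibitem[Au3]{Au3} J. Audibert, \emph{Zariski-dense Hitchin representations in uniform lattices}, Math. Ann. 392 (2025).
\bibitem[ADLM]{ADLM} J. Audibert, S. Douba, G.-S. Lee and L. Marquis, \emph{Zariski-closures of linear reflection groups}, arXiv:2504.01494.
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem[BEG]{BEG} M. Bj\"orklund, M. Einsiedler and A. Gorodnik, \emph{Quantitative multiple mixing}, J. Eur. Math. Soc. 22 (2020).
\bibitem[Bor]{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem[Bow]{Bow} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).
\bibitem[BILW]{BILW} M. Burger, A. Iozzi, F. Labourie and A. Wienhard, \emph{Maximal representations of surface groups: symplectic Anosov structures}, Pure Appl. Math. Q. 1 (2005).
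\bibitem[CW]{CW} D. Calegari and A. Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Do]{Do} S. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).
\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem[FG]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
\bibitem[KV]{KV} V. Kac and E. Vinberg, \emph{Quasi-homogeneous cones}, Mat. Zametki 1 (1967).
\bibitem[KLM]{KLM} J. Kahn, F. Labourie and S. Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. 232 (2024).
\bibitem[KM1]{KM1} J. Kahn and V. Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).
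\bibitem[KM2]{KM2} J. Kahn and V. Markovi\'c, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. 182 (2015).
\bibitem[KW]{KW} J. Kahn and A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).
\bibitem[LRT]{LRT} D. Long, A. Reid and M. Thistlethwaite, \emph{Zariski dense surface subgroups in $\SL(3,\Z)$}, Geom. Topol. 15 (2011).
\bibitem[LT1]{LT1} D. Long and M. Thistlethwaite, \emph{Zariski dense surface subgroups in $\SL(4,\Z)$}, Exp. Math. 27 (2018).
\bibitem[LT2]{LT2} D. Long and M. Thistlethwaite, \emph{Zariski dense surface groups in $\SL(2k+1,\Z)$}, Geom. Topol. 28 (2024).
\bibitem[LY]{LY} Q. Luo and C. Yu, \emph{Genus two surface subgroups in uniform lattices of $\PSL_n(\R)$}, arXiv:2612.11594.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Birkh\"auser, 1994.
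\bibitem[PR]{PR} G. Prasad and A. Rapinchuk, \emph{Generic elements of a Zariski-dense subgroup form an open subset}, Trans. Moscow Math. Soc. 78 (2017).
\bibitem[Sa]{Sa} A. Sambarino, \emph{Infinitesimal Zariski closures of positive representations}, J. Differential Geom. 128 (2024).
\end{thebibliography}

\end{document}
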